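# The limit shape of a random walk penalized by its boundary, at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We weight simple random walk on $\mathbb Z^d$ by $e^{-\beta|\partial R_t|}$, where $R_t$ is its range. For every $d\ge2$ and every $\beta>0$ we construct a surface tension and determine the free energy. We prove that the rescaled range concentrates on the minimizers of principal eigenvalue plus anisotropic perimeter. In the plane the limit shape is unique and convex, and the convergence holds in Hausdorff distance. For $d\ge3$ we also prove that the diameter is of order $t^{1/(d+1)}$, as conjectured by Berestycki and Yadin.

## 1. Introduction

Let $X$ be the continuous-time simple random walk on $\mathbb Z^d$, $d\ge2$, with rate one per edge and $X_0=0$. Let $R_t$ be its range.

For $x\in A\subset\mathbb Z^d$, let $H_x(A)$ be either the number of neighbours of $x$ outside $A$ (*edge boundary*) or the indicator that there is such a neighbour (*vertex boundary*). Put $H_x(A)=0$ for $x\notin A$, and write $H_D=\sum_{x\in D}H_x$ and $H=H_{\mathbb Z^d}$. Let $\widehat A$ be either $A$ itself or $A$ with its holes (the finite components of $A^c$) filled. These choices give four models:
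$$Z_t=\mathbf E\,e^{-\beta H(\widehat R_t)},\qquad d\mathbf P^\beta_t=Z_t^{-1}e^{-\beta H(\widehat R_t)}\,d\mathbf P .$$
The natural length scale is $N=t^{1/(d+1)}$.

### Previous results

Berestycki and Yadin [BY] introduced the vertex model with $\widehat A=A$. For $d=2$ they proved that the diameter is of order $N$. For $d\ge3$ they proved $\operatorname{diam}R_t\ge cN$ and $|R_t|\le CN^d$, and conjectured a matching upper bound on the diameter. They left open the existence of a limit shape, and conjectured that it becomes a diamond as $\beta\to\infty$.

Biskup and Procaccia [BP1] studied the planar edge model with holes filled, allowing random edge weights. They proved a shape theorem in the iterated limit $t\to\infty$, then $\beta\to\infty$. At finite $\beta$, the cost of covering a set up to its boundary has the same order as the energy, and they could only bound it. They conjectured a shape theorem for large finite $\beta$, but expected that the shape would not minimize eigenvalue plus perimeter [BP1, §1.5, Remark (4)].

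If the volume of the range is penalized instead, no surface tension appears and the limit is a ball [Bo, BC, DFSX]. For boundary penalization, to my knowledge, neither the existence of the free energy nor a shape theorem was known at any fixed $\beta$ in any dimension $d\ge2$.

### New results

For a norm $\tau$ and a set $E$ of finite perimeter, let $\operatorname{Per}_\tau(E)=\int_{\partial^*E}\tau(\nu_E)\,d\mathcal H^{d-1}$. Call $(f,E)$ *admissible* if $E$ has finite volume and perimeter, $0\le f\in H^1(\mathbb R^d)$, $\|f\|_2=1$, and $f=0$ a.e. outside $E$. Set
$$\chi=\inf_{(f,E)\text{ admissible}}\Big\{\int|\nabla f|^2+\operatorname{Per}_\tau(E)\Big\}.\tag{1.1}$$
Let $E_t=N^{-1}(\widehat R_t+[0,1)^d)$ and $\mu_t=t^{-1}\int_0^t\delta_{X_s/N}\,ds$. Write $\|\cdot\|$ for the $\ell^\infty$ norm in the vertex models and for the $\ell^1$ norm in the edge models.

**Theorem 1.** *Fix $d\ge2$, $\beta>0$ and any of the four models. There is a norm $\tau=\tau_\beta$, defined in (3.2), with*
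$$\beta\|p\|\le\tau(p)\le\beta\|p\|+C_d|p|,\tag{1.2}$$
*such that the following hold as $t\to\infty$.*

*(a) $N^{1-d}\log Z_t\to-\chi$, and the infimum (1.1) is attained.*

*(b) For some $M=M(d,\beta)$, $\mathbf P_t^\beta(\operatorname{diam}R_t\le MN)\to1$.*

*(c) For every $\varepsilon>0$, with $\mathbf P^\beta_t$-probability tending to one, there is a minimizer $(f,E)$ of (1.1) such that $|E_t\triangle E|<\varepsilon$ and $\mu_t$ is within Prokhorov distance $\varepsilon$ of $f^2dx$.*

**Theorem 2.** *Let $d=2$ and $\beta>0$. Up to translations and null sets, (1.1) has a unique minimizer. It consists of a bounded open convex set $U_\beta=-U_\beta$ and its principal Dirichlet eigenfunction. Moreover,*
$$\inf_x\operatorname{dist}_{\rm H}(R_t/N,\;x+U_\beta)\to0\quad\text{in }\mathbf P^\beta_t\text{-probability}.$$
*As $\beta\to\infty$, $\beta^{1/3}U_\beta$ converges to a diamond in the vertex models and to a square in the edge models.*

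Thus eigenvalue plus perimeter is the correct functional at every temperature. For $d\ge3$, I do not prove uniqueness of the minimizer or Hausdorff convergence. Random edge weights are not treated.

### Method

The surface tension is the cost for a closed walk to cover a large plate while paying only for the boundary on one side. Closed walks can be inserted into one another, which gives the lower bound on $Z_t$ (§3).

The main tool is a surgery (§4). We cut the walk along a surface, at scales adapted to the local thickness of the range, and reassemble the pieces along an Eulerian circuit. This gives both the diameter bound (§5) and the sharp upper bound on $Z_t$ (§6).

The classical ingredients are the Donsker–Varadhan change of measure, the blow-up method used in the Wulff construction (see [C]), Gustin's boxing inequality, De Giorgi iteration, and Maurey's sampling argument. For sets of finite perimeter see [AFP].

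## 2. Preliminaries

The lazy walk stays put with probability $1/2$ and moves to each neighbour with probability $1/(4d)$. Run at Poisson rate $4d$, it is the walk above. The number of steps differs from $4dt$ by more than $t/\sqrt N$ with probability at most $e^{-cN^d}$. Given that number, the holding times are independent of the weight, so the two occupation measures are close in probability.

It therefore suffices to treat **the lazy walk with $n=4dN^{d+1}$ steps**, and we do so from now on. Write $R=R_n$ and $Z_n[F]=\mathbf E[e^{-\beta H(\widehat R)};F]$, and define $E_n,\mu_n$ as before. Constants $c,C$ depend only on $d$ and $\beta$ unless stated otherwise, and $n$ is large.

For a lattice cube $Q$ of side $r$, $kQ$ is the concentric cube of side $kr$. We use the standard estimates (see [Ba])
$$\mathbf P_x(X_s=y)\le C(1+s)^{-d/2},\qquad \mathbf P_x\big(\max_{j\le s}|X_j-x|_\infty\ge r\big)\le2d\,e^{-r^2/2s},\tag{2.1}$$
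$$\mathbf P_x(X_s=y,\ R_s\subset3Q)\ge cr^{-d}\qquad(x,y\in Q,\ dr^2\le s\le3dr^2),\tag{2.2}$$
and the relative isoperimetric inequality
$$\min(|A\cap Q|,|Q\setminus A|)\le CrH_Q(A).\tag{2.3}$$

Let $\lambda(S)$ be the principal Dirichlet eigenvalue of $-\Delta$ on $S$, discrete or continuous. For finite $S$, and $v$ a maximum point of a nonnegative principal eigenfunction,
$$\mathbf P_v(R_s\subset S)\ge(1-\lambda(S)/4d)^s,\qquad \mathbf P_x(R_s\subset S)\le|S|^{1/2}e^{-s\lambda(S)/4d}.\tag{2.4}$$

Two facts about the energy are immediate. First, $H_x(\widehat A)>0$ only if $x\in A$. Second, if $x\in A$, adding neighbours of $x$ to $A$ does not increase $H_x(A)$. Hence $A\mapsto H(\widehat A)$ is subadditive under unions.

**Lemma 2.1.** *Suppose $W$ contains every site of $\widehat R\cap D$ that has a neighbour outside $D$, and $A\supset(R\cap D)\cup W$. Then*
$$H_x(\widehat A)\le 1_D(x)H_x(\widehat R)+H_x(W)+2d\cdot1\{x\in A\setminus(W\cup(\widehat R\cap D))\}.$$

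*Proof.* A path that starts in $\widehat R\cap D$ and avoids $A$ stays in $(\widehat R\setminus R)\cap D$. So $\widehat A\supset\widehat R\cap D$. Only $x\in A$ matters. If $x\in W$, compare $\widehat A$ with $W$. If $x\in(\widehat R\cap D)\setminus W$, all its neighbours lie in $D$, and we compare with $\widehat R$. Otherwise use $H_x\le2d$. ∎

## 3. The surface tension and the lower bound

### Gluing and filling

Let $\mathcal L_{v,T}(A)=\mathbf P_v(R_T=A,\ X_T=v)$. A *loop measure* of length $T\ge1$ with *core* $W\neq\emptyset$ is a measure carried by supersets of $W$ and dominated by $\mathcal L_{v,T}$ for some $v$.

**Lemma 3.1 (gluing).** *Let $\nu_1,\dots,\nu_k$ be loop measures with lengths $T_i$ and cores $W_i$. Suppose the graph joining $i$ and $j$ when $W_i,W_j$ meet or are adjacent is connected. Then for each $v\in\bigcup W_i$, the image of $\bigotimes\nu_i$ under union is at most $\prod_i(CT_i)\cdot\mathcal L_{v,T}$, where $T=\sum T_i+2(k-1)$.*

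*Proof.* Shifting a loop cyclically to its first visit to a given site is at most $T_i$-to-one. So $\nu_i\le T_i\mathcal L_{x,T_i}$ for all $x\in W_i$.

Order the cores so that $v\in W_1$ and each later $W_i$ has a site $x_i$ equal or adjacent to a site $y_i$ of an earlier core. At the first visit to $y_i$, insert a step to $x_i$, the $i$-th loop, and a step back. This is injective and multiplies probabilities, up to a factor at least $(4d)^{-2}$. ∎

The *Whitney cubes* of a finite set $S$ are the maximal dyadic cubes $Q\subset S$ such that $3Q\subset S$ or $|Q|=1$. They partition $S$.

**Lemma 3.2 (filling).**

*(a) Each cube $Q$ of side $r$ is the core of a loop measure of length at most $Cr^{d+1/2}$ and mass at least $e^{-Cr^{d-3/2}}$, carried by subsets of $3Q$ (by $Q$ itself if $r=1$).*

*(b) If $S\ni v$ is connected and its Whitney cubes have sides $r_i$, then $\mathcal L_{v,T}(S)\ge\exp(-C\sum r_i^{d-3/2})$ for some $T\le C\sum r_i^{d+1/2}$. For a cube $S$ of side $r$, these bounds are $e^{-Cr^{d-1}}$ and $Cr^{d+1/2}$.*

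*Here $C$ depends only on $d$.*

*Proof.* (a) For $r=1$ take one lazy step. Otherwise take $k=\lceil C'r^{d-3/2}\rceil$ consecutive segments of duration $3dr^2$. Require them to stay in $3Q$, have endpoints in $Q$, and close up. By (2.2) this has probability at least $c^kr^{-d}$. Given the endpoints, the segments are independent.

By (2.1) and (2.2), the number of visits to a given $z\in Q$ in the middle third of a segment has mean at least $cr^{2-d}$ and second moment at most $Cr^{2-d}\log r$. So each segment hits $z$ with probability at least $cr^{2-d}/\log r$. For large $C'$, a union bound shows that $Q$ is covered with conditional probability at least $1/2$.

(b) Glue the measures from (a). A cube of side $r$ has at most $C(r/s)^{d-1}$ Whitney cubes of side $s$. ∎

### Definition of $\tau$

For an open set $O\subset\mathbb R^d$, let $[O]$ be the set of sites $x$ such that $x+(-\frac12,\frac12)^d$ meets $O$. It is connected if $O$ is.

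Let $u$ be a unit vector. A *$(u,L,w)$-plate* is a set $B=[O]$, where $O$ is a box centred at $0$ with half-width $w$ in direction $u$ and half-width $L$ in $d-1$ orthogonal directions. Put
$$\mathbb H=\{x\in\mathbb Z^d:x\cdot u<0\},\qquad H^+(A)=\sum_{x\notin\mathbb H}H_x\big(\widehat{A\cup\mathbb H}\big),$$
$$z(B)=\sup_{T\ge1}\frac1T\,\mathbf E_0\big[e^{-\beta H^+(R_T)};\ B\subset R_T,\ X_T=0\big].\tag{3.1}$$
Define
$$\sigma_w(u)=\liminf_{L\to\infty}\ \inf_B\frac{-\log z(B)}{(2L)^{d-1}},\qquad\sigma=\lim_{w\to\infty}\sigma_w,\qquad \tau(p)=\inf_{p_1+\dots+p_k=p}\sum_i\sigma(p_i).\tag{3.2}$$
Here $B$ ranges over $(u,L,w)$-plates, $\sigma_w$ is nondecreasing in $w$, and $\sigma$ is extended homogeneously to $\mathbb R^d$.

At least $(|u_i|-o(1))(2L)^{d-1}$ lattice lines in direction $i$ meet $B\setminus\mathbb H$. Follow each one away from $\mathbb H$ to its last site in $A$. This shows $H^+(A)\ge(\|u\|-o(1))(2L)^{d-1}$ for finite $A\supset B$, with asymptotic equality for $A=B$. Lemma 3.2(b) gives $T^{-1}\mathcal L_{0,T}(B)\ge e^{-C_dL^{d-1}}$ for some $T$ when $L\ge w$.

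So $\sigma$ satisfies (1.2), and hence so does $\tau$. Being even, homogeneous and subadditive, $\tau$ is a norm.

### The lower bound

A *polyhedron* is the interior of a finite union of $d$-simplices.

**Lemma 3.3.** *For admissible $(f,E)$ there are polyhedra $U_k$ and $g_k\in C_c^\infty(U_k)$ such that $g_k\to f$ in $H^1$, $|U_k\triangle E|\to0$ and $\operatorname{Per}_\tau(U_k)\to\operatorname{Per}_\tau(E)$.*

*Proof.* Let $f_\delta,v_\delta$ be mollifications of $f,1_E$ at scale $\delta$. Put $g_\delta=\psi(v_\delta)f_\delta$, where $\psi$ is smooth, equal to $0$ on $[0,\frac12]$ and to $1$ on $[\frac34,1]$.

Where $v_\delta(x)\le\frac34$, the function $f$ vanishes on a fixed fraction of $B(x,\delta)$. By Poincaré's inequality, $|f_\delta(x)|\le C\delta\,\mathcal M|\nabla f|(x)$, where $\mathcal M$ is the maximal function. Hence
$$|f_\delta\nabla\psi(v_\delta)|\le C\,\mathcal M|\nabla f|\cdot1\{\tfrac12\le v_\delta\le\tfrac34\}\to0\quad\text{in }L^2 .$$
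Since $\nabla f=0$ a.e. outside $E$, it follows that $g_\delta\to f$ in $H^1$.

By the coarea formula and convexity, $\int_0^1\operatorname{Per}_\tau(\{v_\delta>s\})\,ds\le\operatorname{Per}_\tau(E)$. Lower semicontinuity, Fatou's lemma and Sard's theorem give $s\in(0,\frac12)$ and a sequence $\delta\to0$ along which the sets $\{v_\delta>s\}$ are smooth and converge to $E$ in volume and in $\tau$-perimeter. These sets are bounded and contain $\operatorname{supp}g_\delta$. Approximate them by polyhedra. ∎

**Proposition 3.4.** $\liminf N^{1-d}\log Z_n\ge-\chi$.

*Proof.* We first show that, for each polyhedron $U$,
$$\liminf N^{1-d}\log Z_n\ge-\lambda(U)-\int_{\partial U}\sigma(\nu_U).\tag{3.3}$$
Passing to a component, assume that $U$ is connected. Let $S=[NU]$. Fix $\varepsilon>0$ and a large $w$.

For each facet, with outer normal $u$, fix a $(u,L,w)$-plate $B$ with $L$ large, and a time $T$ at which the expression in (3.1) exceeds $\exp(-(\sigma(u)+\varepsilon)(2L)^{d-1})$. Tile the corresponding facet of $NU$ by $(d-1)$-cubes of side $2(L-2d)$ aligned with $B$. Discard the tiles within a large constant distance of the $(d-2)$-faces.

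For each remaining tile choose a site $o$ on the inner side of the facet, within distance $d$ of the centre of the tile. Take $\mathcal L_{o,T}$ restricted to sets $A_o\supset o+B$. Within distance $10dT$ of $o$, the half-space $o+\mathbb H$ lies in $S$.

The plates cover all but $O(N^{d-2})$ of the sites within distance $w/2$ of $\partial(NU)$. For each Whitney cube of $S$ not contained in the union of the plates, take the measure of Lemma 3.2(a). All but $O(N^{d-2})$ of these cubes have side $r\ge cw$, and at most $C_U(N/r)^{d-1}$ have side $r$. So
$$\sum r^{d-3/2}\le C_Uw^{-1/2}N^{d-1}+O(N^{d-2}).$$

Glue all these measures. The resulting range is $A=S\cup\bigcup A_o$, and the length is $O(N^{d+1/2})<n$.

If $x\in A_o\setminus(o+\mathbb H)$, then $H_x(\widehat A)$ is at most the corresponding term of $H^+(A_o-o)$. Indeed, the holes of $A_o\cup(o+\mathbb H)$ lie within distance $2dT$ of $o$, where $A$ contains $A_o\cup(o+\mathbb H)$. Every other boundary site of $\widehat A$ is a boundary site of $S$ lying in no plate. Therefore
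$$H(\widehat A)\le\sum_oH^+(A_o-o)+O(N^{d-2}).$$

By translation invariance we may start at the site $v\in S$ of (2.4). Run the glued loop and then stay in $S$. Sampling a smooth test function gives $\lambda(S)\le(\lambda(U)+o(1))N^{-2}$. Letting $n\to\infty$, then $L,w\to\infty$ and $\varepsilon\to0$, proves (3.3).

Now suppose a facet has unit normal $p'+p''$, with $p',p''$ not parallel. Cover it with thin parallel triangular ridges whose faces have normals along $p'$ and $p''$. Per unit area of the facet, these faces have areas tending to $|p'|$ and $|p''|$, and the remaining area is negligible. The polyhedron grows, so $\lambda$ does not increase. For parallel vectors, $\sigma(p'+p'')\le\sigma(p')+\sigma(p'')$ holds already. Iterating, we may replace $\sigma$ by $\tau$ in (3.3). Lemma 3.3 finishes the proof. ∎

In particular $Z_n\ge e^{-CN^{d-1}}$. So $H(\widehat R)\le CN^{d-1}$ with probability tending to one under the weighted measure. For $d=2$ this already gives Theorem 1(b).

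## 4. Cutting and sewing

### Covers

The *content* of a family of cubes is the sum of their sides raised to the power $d-1$. An *optimal cover* of a finite set is a cover by disjoint dyadic cubes with least content.

**Lemma 4.1.** *Let $\mathcal Q$ be an optimal cover of $A$.*

*(a) At least half of the dyadic parent of each $Q\in\mathcal Q$ is uncovered.*

*(b) If $P$ is a dyadic cube and $|A\cap P|\le|P|/2$, an optimal cover of $A\cap P$ has content at most $CH_P(A)$.*

*(c) A subfamily $\mathcal Q'\subset\mathcal Q$ has content at most $CH_D(A)$, where $D=\bigcup_{Q\in\mathcal Q'}3Q$.*

*(d) Given a set $V$, there are at most $e^{C(k+|V|)}$ families of disjoint dyadic cubes with content at most $k$ such that each component of their union meets $V$.*

*Proof.* (a) Let $Q$ have side $r$. The cubes of $\mathcal Q$ in its parent have side at most $r$ and, by optimality, content at most $(2r)^{d-1}$. So their volume is at most $r(2r)^{d-1}$.

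(b) For $x\in A\cap P$, take the smallest dyadic cube containing $x$ in which $A$ has density at most $\frac12$. Its density exceeds $2^{-d-1}$. Apply (2.3) to the maximal cubes so obtained.

(c) The maximal parents $P$ of cubes of $\mathcal Q'$ are disjoint and lie in $D$. In each of them, $\mathcal Q$ restricts to an optimal cover of $A\cap P$. Apply (a) and (b).

(d) Start a queue with $V$. For each site in the queue, reveal whether it lies in an undiscovered cube. If so, reveal the side $2^j$ of that cube, using $j+1$ bits, and append its outer neighbours to the queue. This encodes the family in $C(k+|V|)$ bits. ∎

### Legs

Let $\mathcal Q$ be a finite family of disjoint dyadic cubes. Wait until the walk is in some $Q\in\mathcal Q$, say of side $r$. A *leg* then starts. It ends when the walk has moved $\ell^\infty$-distance $4r$, or after $4dr^2$ steps, whichever comes first. Then repeat; the next leg may start immediately.

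A leg stays in $9Q$. If its duration is $t$, then $t\ge4$, and we call $\alpha=4dr^2/t\ge1$ its *action*.

Fix a set $O$. Declare some cubes *porous*, subject to the condition that $O$ contains half of the parent of each porous cube. The *score* of a leg is $c_0\alpha$ if its cube is porous, and $c_0\alpha-t/r^2$ otherwise.

**Lemma 4.2.** *There is $c_0=c_0(d)>0$ such that, for every starting point and every $T$, the total score $\Sigma$ of the legs completed by time $T$ satisfies*
$$\mathbf P(\Sigma\ge y,\ R_T\cap O=\emptyset)\le e^{-y},\qquad\mathbf E[e^{\Sigma/2};\ R_T\cap O=\emptyset]\le2.$$

*Proof.* Condition on the past at the start of a leg. By (2.1), $\mathbf P(\alpha>y)\le2de^{-2y/d}$, so $\mathbf Ee^{c_0\alpha}\to1$ uniformly as $c_0\to0$.

If the cube is porous, (2.2) applied to its parent shows that the leg ends in $O$ with probability at least $c$. For any cube, $t/r^2\ge c$ with probability at least $\frac12$. So for small $c_0$, the variable $e^{\rm score}1\{\text{the leg avoids }O\}$ has conditional mean at most one.

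The maximal inequality for the product of these variables gives the first bound. Integrating gives the second. ∎

### Cutting along a set $D$

Let $D\subset\Lambda\subset\mathbb Z^d$, and let $L$ be a length scale. A *gate* is a cube $9Q$, $Q\in\mathcal Q$, that meets both $D$ and $D^c$. A *gate leg* is a leg started in such a $Q$. Assume that:

- every visited endpoint of an edge between $D$ and $D^c$ lies in a cube of $\mathcal Q$;
- the gates lie in $\Lambda$ and have content at most $CL^{d-1}$;
- the walk spends time at most $CL^{d+1}$ in $\Lambda$.

The walk then passes between $D$ and $D^c$ only during gate legs.

Number the times spent in $\Lambda$ consecutively, and call this numbering the *clock*. Strictly inside each completed gate leg of duration $t$, choose a dyadic interval of $s>t/4$ consecutive clock values. This interval is a *cut*. The times $0$ and $n$ also count as cuts, with $s=1$ and one-site gates $\{X_0\}$ and $\{X_n\}$.

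A *piece* runs from the last time of one cut to the first time of the next. Apart from an initial and a final portion within gate legs, it stays in $D$ or in $D^c$. We *keep* the pieces of the first kind. The cuts at $0$ and $n$ are dropped unless they bound a kept piece. If $\omega$ is the union of the ranges of the kept pieces, then
$$\omega\text{ and }R\cap D\text{ agree outside the gates.}\tag{4.1}$$

The *plan* $\pi$ records each cut, its gate, and whether the following piece is kept. Its *weight* is
$$\kappa(\pi)=\sum_{\rm cuts}\big(1+\log_+(L^2/s)\big).$$
A gate leg with cube of side $r$ and action $\alpha$ contributes at most
$$C\big(1+\log_+(L/r)\big)\sqrt\alpha.\tag{4.2}$$

**Lemma 4.3 (counting).** *For a given family of gates and $0<\theta\le e^{-d-1}$,*
$$\sum_\pi\theta^{\kappa(\pi)}\le\exp(C\theta L^{d-1}).$$

*Proof.* For a cut of dyadic length $s\le CL^2$ there are at most $CL^{d+1}/s$ positions. Its gate has side at least $c\sqrt s$, so there are at most $C(L^2/s)^{(d-1)/2}$ choices of gate. A plan is a set of marked cuts, so the sum is at most
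$$\exp\Big(C\theta L^{d-1}\sum_s(L^2/s)^{(d+1)/2}\min(1,s/L^2)^{d+1}\Big).$$
The inner sum is bounded. ∎

A plan prescribes the duration of the $k$-th kept piece and its initial and final gates $G_k^-,G_k^+$. On tuples of paths with these durations, define
$$m_\pi=\bigotimes_k\ (|G_k^-||G_k^+|)^{-1/2}\sum_{x\in G_k^-}\mathbf P_x(\,\cdot\,;\text{ the path ends in }G_k^+).$$
The normalization is symmetric under time reversal.

**Lemma 4.4 (decoupling).** *Cut simultaneously in disjoint sets $\Lambda_i$, each with its own clock and scale. If $\Phi_i\ge0$ is a function of the kept pieces in $\Lambda_i$, then*
$$\mathbf E\Big[\prod_i\Phi_i;\text{ the plans are }(\pi_i)\Big]\le\prod_ie^{C\kappa(\pi_i)}\int\Phi_i\,dm_{\pi_i}.$$

*Proof.* Enumerate all kept pieces and prescribe their paths $\gamma_k$. The cut preceding the $k$-th piece, of length $s_k$, begins when a given clock shows a given value. This is a stopping time $\zeta_k$. Given the past at $\zeta_k$, the walk follows $\gamma_k$ from time $\zeta_k+s_k-1$ with probability at most
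$$p_k=Cs_k^{-d/2}\,\mathbf P_{\gamma_k(0)}(\gamma_k).$$

The probability that all this happens on non-overlapping time intervals is at most $\prod p_k$. To see this, split according to which $\zeta_k$ comes first. These events are disjoint, and each is determined at the corresponding $\zeta_k$. Then apply induction, conditionally on the past at the end of that piece.

Finally, $s_k^{-d/2}(|G_k^-||G_k^+|)^{1/2}\le C(L^2/s_k)^{d/2}$. ∎

The order in which the walk visits the different $\Lambda_i$ contributes no factor to this bound.

A *wire* is a fixed lattice path, possibly of length zero, from one gate $G$ to another gate $G'$. Its *cost* is $1+\text{length}+\log(|G||G'|)$.

**Lemma 4.5 (sewing).** *Fix a plan $\pi$ and a family of at least two gates, all of side at most $r$, that includes the gates of $\pi$. Fix wires of total cost $J$ forming a spanning tree on this family. Declare some gates, of total content $F$, to be filled. Let $W_0$ be the union of the wires and of the cubes $3G$ for filled $G$.*

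*Then there are $v$ and $T$, with $T$ exceeding the total duration of the kept pieces by at most $Cr^2(\kappa+J+F)$, such that for all $\Psi\ge0$,*
$$\mathbf E_v[\Psi(R_T);X_T=v]\ge e^{-C(\kappa+J+F+\log T)}\int\min_A\Psi(A)\,dm_\pi .$$
*The minimum is over sets with $\omega\cup W_0\subset A\subset\omega\cup W_0\cup\bigcup_G3G$.*

*Proof.* Form the multigraph whose vertices are the gates and whose edges are the kept pieces and the wires. Working inward from the leaves of the tree, use each wire once or twice so that all degrees are even. Fix an Eulerian circuit starting with a wire.

Concatenate the edges in this order, reversing them where necessary. At each passage through a gate $G$, join the two endpoints by a path in $3G$ of duration $d\,(\text{side of }G)^2$. By (2.2), these connecting paths have total probability at least $c/|G|$.

Each passage uses two edge ends, so each end receives a factor $c|G|^{-1/2}$. For the pieces this is the normalization of $m_\pi$. For the wires it is accounted for in $J$. All durations are fixed in advance, so the concatenation is injective.

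The resulting loop contains all the wires. Glue to it a loop with range exactly $3G$ for each filled $G$, using Lemmas 3.1 and 3.2(b). ∎

## 5. The diameter bound

In this section $d\ge3$. Surgery changes the number of steps, so we first compare different durations.

**Lemma 5.1.** *For every $M'$ there is $C'$ such that, for $T\le5n/4$,*
$$Z_T[\operatorname{diam}R_T\le M'N]\le Z_n\exp\big((T-n)_++C(n-T)_+N^{-2}+C'N\big).$$
*The constant $C$ does not depend on $M'$.*

*Proof.* Suppose $T\ge n$. The weight depends only on the sequence of non-lazy steps. There are more than $3n/4$ of these with probability at most $e^{-cn}\le Z_n$. For $k\le3n/4$ we have $2^{-T}\binom Tk\le2^{T-n}\,2^{-n}\binom nk$. This proves the claim for $T\ge n$. For $T<n/2$, use $Z_T\le1$ and $Z_n\ge e^{-CN^{d-1}}$.

Suppose $n/2\le T<n$. We claim that for a large constant $K$, the paths with $\lambda(R_T)>KN^{-2}$ have total weight at most $2Z_n$. Discarding weight $Z_n$, assume $H(\widehat R_T)\le CN^{d-1}$. Let $B$ be the union of an optimal cover of $\widehat R_T$. By Lemma 4.1, $|B|\le CN^d$, and there are at most $e^{CN^{d-1}}$ choices of $B$.

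Equip functions supported on $B$ with the Dirichlet inner product. Evaluation at $x$ is represented by the Green function $g_x$, and $\|g_x\|^2\le C$. For $S\subset B$, let $u_S$ solve $-\Delta u_S=1$ on $S$ and vanish elsewhere. Put
$$\mathcal T(S)=\|u_S\|^2=\operatorname{dist}\big(u_B,\operatorname{span}\{g_x:x\in B\setminus S\}\big)^2 .$$
We have $u_B-u_S=\sum_{x\in B\setminus S}(1+\Delta u_S(x))g_x$. The coefficients are nonnegative and have sum at most $|B|$.

Take $S=R_T$. Sample $k=\lceil N^{d-3/2}\rceil$ sites independently, in proportion to these coefficients, and approximate the sum by the corresponding empirical average. Computing the variance gives a set $O\subset B\setminus R_T$ with $|O|\le k$ and
$$\mathcal T(B\setminus O)\le\mathcal T(R_T)+C|B|^2/k .$$

By (2.1), a normalized principal eigenfunction is bounded by $C\lambda^{d/4}$, so its sum is at least $c\lambda^{-d/4}$. The spectral expansion then gives
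$$c\lambda(S)^{-1-d/2}\le\mathcal T(S)\le|S|/\lambda(S).$$
Thus $\lambda(R_T)>KN^{-2}$ implies $\lambda(B\setminus O)\ge cK^{2/(d+2)}N^{-2}$. Summing (2.4) over the $e^{CN^{d-1}}$ pairs $(B,O)$ proves the claim.

Extend each remaining path by a shortest route to the site $v\in R_T$ of (2.4), and then keep it in $R_T$, stopping at time $n$. The extension has probability at least $\exp(-CM'N-CK(n-T)N^{-2})$ and raises the energy by at most $CM'N$. ∎

**Proof of Theorem 1(b).** We choose constants in this order: $\gamma$ small, $\eta$ small, $M_1$ large, $M$ large. The constants $C$ are independent of all four. Put $\xi=\eta^{1/4}$. We may assume $H(\widehat R)\le CN^{d-1}$.

*Step 1: the cost beyond a level.* Let $\mathcal Q$ be an optimal cover of $\widehat R$. Partition $\mathbb Z^d$ into blocks of side $\lceil N\rceil$. Let $\Gamma$ be the union of the blocks that contain $X_0$ or $X_n$, or that meet $9Q$ for some $Q\in\mathcal Q$ of side greater than $\eta N$. It consists of at most $C_\eta$ blocks.

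Put $D_a=\{x:\operatorname{dist}_\infty(x,\Gamma)\le a\}$. We say *beyond $a$* for "in $D_a^c$". Let $H(a)=H_{D_a^c}(\widehat R)$, and let $\Theta(a)$ be the time spent beyond $a$.

For a power of two $1\le\ell\le N$, subdivide the cubes of $\mathcal Q$ of side greater than $\ell$ into cubes of side $\ell$. Let $\mathcal Q(a,\ell)$ consist of the resulting cubes $Q$ for which $9Q$ lies beyond $a$. Declare those of side less than $\ell$ porous, with $O$ the set of sites beyond $a$ not covered by $\mathcal Q$. Let $\Sigma(a,\ell)$ be the total score for this family. Its legs are all completed, because $X_n\in\Gamma$. For integer levels set
$$\mathcal C(a)=\max\Big\{H(a),\ \max_{a\le a'\le2N,\ \ell}\Sigma(a',\ell)\Big\}.$$

Apply Lemma 4.2 with a union bound over $\mathcal Q,X_n,a',\ell$. For a constant $K\ge1$ independent of $\eta$, we get $\mathcal C(\lceil N\rceil)\le KN^{d-1}$ outside an event of weight $o(Z_n)$.

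*Step 2: a layer across which the cost does not halve.* For a large constant $C_1$, define
$$Y_j=2^{-j}KN^{d-1},\quad\rho_j=\min\big(\eta N,C_1Y_j^{1/(d-1)}\big),\quad g_j=\big\lceil\sqrt{\rho_jN}+N(N/Y_j)^{1/(2d)}\big\rceil,$$
and let $a_0=\lceil N\rceil$, $a_{j+1}=a_j+4g_j$. Let $j_*$ be the first index with $Y_{j_*}<M_1N$. Summing geometric series,
$$\sum_{j<j_*}g_j\le CN\big(\sqrt\eta\log(1/\eta)+M_1^{-1/(2d)}\big),$$
so $a_{j_*}\le2N$.

Suppose $\operatorname{diam}R>MN$. Then $\widehat R$ has boundary sites in at least $cMN$ parallel lattice hyperplanes, of which at most $C_\eta N$ meet $D_{2N}$. So $H(2N)>M_1N$ if $M$ is large. Hence there is a first $j<j_*$ with $\mathcal C(a_{j+1})>Y_{j+1}$. Write $Y,\rho,g$ for $Y_j,\rho_j,g_j$, and note that $Y\ge M_1N$.

We claim that if $i\le j$, $Q\in\mathcal Q$, and $9Q$ has a site beyond $a_i+g_i$, then $Q$ has side at most $\rho_i$. Its side is at most $2\rho_i$, by induction or, for $i=0$, by the definition of $\Gamma$. Since $g_i\ge\eta^{-1/2}\rho_i$, all of $9Q$ lies beyond $a_i$. Lemma 4.1(c) and $H(a_i)\le Y_i$ give the claim. For $i=j$, the same lemma shows that these cubes have total content at most $CY$.

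For the largest $\ell$, all cubes of $\mathcal Q(a_j+g,\ell)$ are porous. So this family has at most $Y/c_0$ legs, and
$$\Theta(a_j+2g)\le C\rho^2Y.$$

*Step 3: the cut.* For $a\in I=[a_j+2g,a_j+3g]$, let $\ell(a)\ge1$ be the least power of two with $\Theta(a)\le\ell(a)^2Y$. Thus $\ell(a)\le C\rho$. Let $b_\ell$ be the least $a\in I$ with $\ell(a)\le\ell$. The total action for $\mathcal Q(b_\ell,\ell)$ is at most
$$c_0^{-1}\big(\Sigma(b_\ell,\ell)+\Theta(b_\ell)/\ell^2\big)\le2Y/c_0 .$$

All but $C\rho$ levels $a\in I$ satisfy $a>b_\ell+10\ell$ with $\ell=\ell(a)$. For these levels, cut along $D_a$ using $\mathcal Q(b_\ell,\ell)$, with $\Lambda=\mathbb Z^d$ and $L=N$. A cube of side $r$ gives a gate for at most $9r$ levels. By (4.2), the sum of $\kappa$ over these levels is at most
$$CY\sum_{\ell\le C\rho}\ell\log(N/\ell)+Cg\log N\le CY\rho\log(N/\rho)+Cg\log N.$$

Call $Q\in\mathcal Q$ *near* if $9Q$ meets both $D_a$ and $D_a^c$, and let $q$ be the number of near cubes. Summed over $a\in I$, their number is at most $CY$ and their content is at most $C\rho Y$.

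Around a near cube, $\partial D_a$ lies in at most $C$ coordinate hyperplanes. So the gates arising from a near cube of side $r$ have content at most $Cr^{d-1}$, and can be visited by a path of that length.

Since $\rho/g\le\sqrt{\rho/N}\le\sqrt\eta$, some level $a$ satisfies
$$\kappa\log(N/\rho)\le\xi Y,\qquad\text{content of near cubes and gates}\le\xi Y,\qquad q\le CY/g.\tag{5.1}$$
Fix this $a$ and $\ell=\ell(a)$.

*Step 4: sewing.* Each kept piece and each tripled gate lies in one component of $D_{3N}$. Translate every component, with its contents, so that it contains the origin. Everything now lies in a cube of side $C_\eta N$.

Any $k$ points in this cube can be visited by a path of length $C_\eta Nk^{1-1/d}$: divide the cube into about $k$ subcubes and visit them in turn. Since $q\le C(Y/N)^{1+1/(2d)}$ and $Y\ge M_1N$, we have $C_\eta N(q+2)^{1-1/d}\le\xi Y$. So we can link all the gates in a chain by wires of total cost at most $C\xi Y$.

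Fill every gate and apply Lemma 4.5. The new range is exactly $A=\omega\cup W_0$, after the translations. Put $\Phi=e^{-\beta H(\widehat A)}$. By (4.1), Lemma 2.1 in each component, and subadditivity,
$$e^{-\beta H(\widehat R)}\le e^{-\beta H(a)+C\xi Y}\,\Phi.\tag{5.2}$$

The gate legs last at most $C\ell^2\kappa$ steps in total, so the new duration satisfies
$$|T-n+\Theta(a)|\le C\xi\ell^2Y .$$
If $\ell>1$, then $\Theta(a)>\ell^2Y/4$, so $T\le n$. If $\ell=1$, then $T\le n+C\xi Y$. In both cases $n-T\le2\ell^2Y\le C\eta^2N^2Y$. Lemmas 4.5 and 5.1 now give, for large $M_1$,
$$\int\Phi\,dm_\pi\le e^{C\xi Y}Z_n.\tag{5.3}$$

*Step 5: summation.* Fix $j$. The number of choices of $\Gamma,X_n,a,\ell$ and the near cubes is at most $N^{C_\eta+Cq}\le e^{\xi Y}$. These data determine the gates. By (5.1) and Lemma 4.3 with $\theta=(\rho/N)^d$, the sum of $e^{C\kappa}$ over the relevant plans is at most $e^{C\xi Y}$.

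By (5.2), (5.3) and Lemma 4.4, the paths with $H(a)\ge\gamma Y$ therefore have weight at most $e^{(C\xi-\beta\gamma)Y}Z_n$.

Suppose instead that $H(a)<\gamma Y$. As $\mathcal C(a_{j+1})>Y/2$, we have $\Sigma(a',\ell')>Y/2$ for some $a'\ge a_{j+1}$ and some $\ell'$. Let $\mathcal Q'$ consist of the cubes of $\mathcal Q$ that have a site beyond $a$. By Lemma 4.1(c), its content is at most $(\xi+C\gamma)Y$. Since $\widehat R$ is connected, each component of its union contains a near cube. By Lemma 4.1(d), there are at most $e^{Y/8}$ choices of $(\mathcal Q',a',\ell')$. Such a choice determines $\mathcal Q(a',\ell')$ and its set $O$.

The legs of that family stay away from $D_a$ and the gates. Hence $\Sigma(a',\ell')$ is a sum of scores $\Sigma_k$, each a function of one discarded piece. Insert the factor
$$e^{-Y/4}\prod_ke^{\Sigma_k/2}\,1\{\text{piece }k\text{ avoids }O\},$$
which is at least one. Here the plan fixes all cut times. By the Markov property and Lemma 4.2, each discarded piece adds at most a factor $2$ to the bound of Lemma 4.4. So these paths have weight at most $e^{(C\xi-1/8)Y}Z_n$.

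For small $\eta$, both bounds are at most $e^{-c\gamma Y}Z_n$. Summing over $j$ gives $o(Z_n)$. ∎

## 6. The sharp upper bound

Now let $d\ge2$, and put $m_n=N^{1-d}\sum_xH_x(\widehat R)\delta_{x/N}$. For a large constant $K$, the event
$$\operatorname{diam}R\le KN,\qquad H(\widehat R)\le KN^{d-1}\tag{6.1}$$
has weight $(1-o(1))Z_n$. On this event, $(E_n,\mu_n,m_n)$ lies in a compact metric space $\mathcal X$, with the $L^1$ topology for sets of bounded perimeter and the weak topology for measures.

If $\mu=f^2dx$ with $(f,E)$ admissible, define
$$\mathcal J(E,\mu,m)=\int|\nabla f|^2+\operatorname{Per}_\tau(E)+\beta\,m(\mathbb R^d\setminus\partial^*E).$$
Otherwise put $\mathcal J=\infty$.

**Proposition 6.1.** *Along a sequence $n\to\infty$, let $F_n$ be subevents of (6.1) on which $(E_n,\mu_n,m_n)\to(E,\mu,m)$ uniformly. If $Z_n[F_n]\ge e^{-(b+o(1))N^{d-1}}$, then $\mathcal J(E,\mu,m)\le b$.*

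*Proof.* We may discard events of probability at most $e^{-(b+1)N^{d-1}}$, which we call *negligible*. Constants may now depend on $K$, $b$ and the function $\varphi$ below, but not on $\gamma,\varepsilon,\delta$.

*Step 1: the bulk term.* Let $\varphi>0$ be smooth and constant outside a compact set, and let $V=-\Delta\varphi/\varphi$. Let $\mathbf P^\varphi$ be the chain obtained by multiplying the transition probability to $y$ by $\varphi(y/N)$ and normalizing. By Taylor expansion, its density over $t$ steps is
$$\exp\Big(O(1)+\frac1{4dN^2}\sum_{j<t}\big(V(X_j/N)+o(1)\big)\Big).\tag{6.2}$$
Therefore
$$Z_n[F_n]=e^{-N^{d-1}(\int Vd\mu+o(1))}\,\mathbf E^\varphi[e^{-\beta H(\widehat R)};F_n].\tag{6.3}$$
In particular $\sup_\varphi\int V\,d\mu\le b$. By the Donsker–Varadhan formula [DV], this supremum is finite only if $\mu=f^2dx$ with $0\le f\in H^1$, and it then equals $\int|\nabla f|^2$.

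*Step 2: $f$ vanishes outside $E$.* Fix $\gamma>0$ and a power of two $\ell\in[\gamma N,2\gamma N]$. In each dyadic cube $P$ of side $\ell$, take an optimal cover of $\widehat R\cap P$. By Lemma 4.1(d), there are at most $e^{CN^{d-1}/\gamma}$ possible outcomes.

The cubes of side less than $\ell$ are porous, with $O$ the uncovered set. By Lemma 4.2, outside a negligible event they have at most $CN^{d-1}/\gamma$ legs. So the walk spends time at most $C\gamma n$ in them.

Each cube $P$ of side $\ell$ in the cover satisfies $|P\setminus\widehat R|\le C\ell H_P(\widehat R)$, by (2.3) or Lemma 4.1(b). A subsequential limit of the rescaled union of these cubes is a closed set $G$ with $\mu(G)\ge1-C\gamma$ and $|G\setminus E|\le C\gamma$. Since $\mu$ is absolutely continuous, letting $\gamma\to0$ gives $\mu(E)=1$.

*Step 3: cells.* Fix a small $\varepsilon>0$, and then a much smaller $\delta>0$. For $y\in\partial^*E$ with outer normal $u$, choose $w=w(y)\ge\varepsilon^{-2}$ with $\sigma_w(u)\ge\tau(u)-\varepsilon$. Let $\Omega$ be a closed cube with centre $y$, half-side $\rho$, and one axis along $u$. For $\mathcal H^{d-1}$-a.e. $y$ and all sufficiently small $\rho$:

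1. $|\Omega\cap(E\triangle\{(x-y)\cdot u<0\})|<\delta\rho^d/w$;
2. $m(\Omega\setminus\partial^*E)<\delta\rho^{d-1}$ and $m(\Omega\cap\{|(x-y)\cdot u|\ge\varepsilon\rho\})<\delta\rho^{d-1}$;
3. $\mu(\Omega)<\delta\rho^{d+1}$;
4. $\mathcal H^{d-1}(\Omega\cap\partial^*E)\ge\rho^{d-1}$ and $\int_{\Omega\cap\partial^*E}\tau(\nu_E)\le(\tau(u)+\varepsilon)(2\rho)^{d-1}$.

Properties 1, 2 and 4 follow from De Giorgi's structure theorem and differentiation with respect to $\mathcal H^{d-1}|_{\partial^*E}$. For property 3, note that $|\nabla f|^2dx$ is singular with respect to this measure, and that $f$ vanishes on a third of $\Omega$. Poincaré's inequality gives
$$\int_\Omega f^2\le C\rho^2\int_\Omega|\nabla f|^2=o(\rho^{d+1}).$$

Vitali's covering theorem for $\mathcal H^{d-1}$ gives finitely many disjoint such cubes $\Omega_i$ with
$$\sum_i\rho_i^{d-1}\le C,\qquad\sum_i\tau(u_i)(2\rho_i)^{d-1}\ge\operatorname{Per}_\tau(E)-C\varepsilon.\tag{6.4}$$
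The *cells* are $\Lambda_i=N\Omega_i\cap\mathbb Z^d$. By property 2, on $F_n$,
$$H(\widehat R)\ge\sum_iH_{\Lambda_i}(\widehat R)+N^{d-1}\big(m(\mathbb R^d\setminus\partial^*E)-C\varepsilon\big).\tag{6.5}$$

*Step 4: cutting in a cell.* Drop the index $i$. Put $L=\rho N$ and $h=\varepsilon L$, and take a power of two $\ell\in(h/400d,\,h/200d]$. Let $x^\perp=(x-Ny)\cdot u$. Let $x^\parallel$ be the largest absolute value of the other coordinates of $x-Ny$ in the frame of $\Omega$.

Consider the dyadic cubes of side $\ell$ that meet $\{x^\parallel\le L-h/2,\ |x^\perp|\le5h\}$. Call such a cube $P$ *upper* if it meets $\{x^\perp\ge3h/2\}$. Replace each upper cube $P$ by an optimal cover of $\widehat R\cap P$, and keep the others whole. This defines $\mathcal Q$.

By properties 1 and 2 and Lemma 4.1(b), the replacing cubes have total content at most $C\delta L^{d-1}$. We call them *small*. Their sides are at most $C\delta^{1/(d-1)}L<\ell$. We declare them porous, with $O$ the uncovered part of the upper cubes.

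Since $\widehat R$ is connected, each component of the union of the small cubes meets the boundary of an upper cube. These boundaries have at most $CL^{d-1}$ sites in all. So there are at most $e^{CL^{d-1}}$ choices of $\mathcal Q$.

By property 3, the time spent in $\Lambda$ is at most $C\delta L^{d+1}$. Hence the legs of the whole cubes satisfy
$$\sum t/\ell^2=4d\sum\alpha^{-1}\le C\delta\varepsilon^{-2}L^{d-1}.\tag{6.6}$$
Apply Lemma 4.2 to all cells together, with a union bound over the covers. Outside a negligible event, the total actions $\mathcal A_i$ in the cells satisfy $\sum_i\mathcal A_i\le CN^{d-1}$.

For an integer $a\in[2h,3h]$, cut along
$$D=\{x^\parallel\le L-4h+a,\ -4h\le x^\perp\le a\},$$
using the clock of $\Lambda$. The gates have content at most $CL^{d-1}$. A small cube of side $r$ gives a gate for at most $Cr$ values of $a$. By (4.2), we can choose $a$ so that there are at most $C\delta L^{d-1}/h$ small gates, and their cuts have total weight at most
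$$\frac Ch\sum_{\text{small legs}}r\big(1+\log(L/r)\big)\sqrt\alpha\le C\varepsilon^{-1}\delta^{1/d}\mathcal A.$$

For the whole cubes, use (4.2), (6.6) and $\sqrt\alpha\le\delta^{1/4}\alpha+\delta^{-3/4}\alpha^{-1}$. Their cuts have total weight at most $C_\varepsilon\delta^{1/4}(\mathcal A+L^{d-1})$. The cuts at $0$ and $n$ have weight $O(\log L)$. For small enough $\delta$ we obtain
$$\sum_i\kappa(\pi_i)\le\varepsilon^2N^{d-1}.\tag{6.7}$$

*Step 5: comparison with $z$.* By property 1 and averaging over heights, there is a site $o$ with $o^\parallel\le d$ and $o^\perp\in[-3h,-2h]$ such that the slab
$$S=\{x\in D:|x^\perp-o^\perp|\le5dw\}$$
satisfies $|S\setminus\widehat R|\le C\delta L^d/h\le\varepsilon L^{d-1}$. Add $\{o\}$ to the family of gates.

Call a gate a *bottom gate* if its convex hull meets the bottom face of the box defining $D$. There are at most $C\varepsilon^{1-d}$ bottom gates. Their triples lie in $o+\mathbb H$, and their intersection graph is connected. Link them in a tree by wires of length zero.

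Every other gate is small, or is one of at most three one-site gates, or is one of at most $C\varepsilon^{2-d}$ gates of side $9\ell$ on the lateral faces. Fill these gates, and join each to a bottom gate by a wire of length at most $Ch$. Then $J+F\le C\varepsilon L^{d-1}$ in Lemma 4.5.

Let $B$ be the $(u,L-3h,w)$-plate aligned with $\Omega$. To the sewn loop, which contains $o$, glue the measures of Lemma 3.2(a) for the dyadic cubes of side in $(w/2,w]$ that meet $o+B$. Their ranges lie in $S$. The factor lost is at most
$$\exp\big(C(L/w)^{d-1}w^{d-3/2}+C\log L\big)\le e^{C\varepsilon L^{d-1}}.$$

Every resulting range $A$ contains $o+B$. With $W=W_0\cup(o+\mathbb H)$, (4.1) gives
$$(R\cap D)\cup W\subset A\cup(o+\mathbb H)\subset(R\cap D)\cup W\cup S.$$
The set $W$ contains all gates, so Lemma 2.1 applies. Summing it over $x\notin o+\mathbb H$ yields
$$H^+(A-o)\le H_\Lambda(\widehat R)+C\varepsilon L^{d-1}.$$

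Fix $a$, $o$ and the gates. Let $\Phi$ be the minimum of $e^{-\beta H^+(A-o)}$ over the ranges $A$ allowed by Lemma 4.5 and this gluing. It is a function of the kept pieces. The final duration is polynomial in $L$, so by (3.1),
$$e^{-\beta H_\Lambda(\widehat R)}\le e^{C\varepsilon L^{d-1}}\Phi,\qquad\int\Phi\,dm_\pi\le e^{C\kappa+C\varepsilon L^{d-1}}z(B).\tag{6.8}$$

*Step 6: summation.* There are $O(N^{d-2})$ gates, so the number of choices of all levels $a_i$, sites $o_i$ and gates is $e^{o(N^{d-1})}$. By (6.7) and Lemma 4.3 with $\theta=\varepsilon$, the sum of $e^{C\sum\kappa(\pi_i)}$ over the relevant plans is at most $e^{C\varepsilon N^{d-1}}$.

The proof of Lemma 4.4 also applies under $\mathbf P^\varphi$. By (6.2), each $p_k$ gains a factor at most $Ce^{Ct_k/N^2}$, where $t_k$ is the duration of the piece and its initial cut. Property 3 gives $\sum t_k\le C\delta N^{d+1}$.

Combining this with (6.3), (6.5) and (6.8), we get, up to the negligible events,
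$$Z_n[F_n]\le\exp\Big(-N^{d-1}\Big[\int V\,d\mu+\beta m(\mathbb R^d\setminus\partial^*E)-C\varepsilon\Big]\Big)\prod_iz(B_i).$$
By (3.2) and (6.4), the product is at most $\exp(-N^{d-1}(\operatorname{Per}_\tau(E)-C\varepsilon))$ for large $n$. Let $\varepsilon\to0$, and then take the supremum over $\varphi$. ∎

## 7. Proofs of the theorems

**Theorem 1(a) and (c).** Let $\mathcal K\subset\mathcal X$ be closed. Suppose the paths satisfying (6.1) whose triple lies in $\mathcal K$ have weight at least $e^{-(b+o(1))N^{d-1}}$ along a subsequence.

Partition $\mathcal K$ into at most $N$ sets whose diameters tend to zero, and keep the heaviest one. By compactness and Proposition 6.1, $\mathcal K$ contains a point with $\mathcal J\le b$.

We always have $\mathcal J\ge\chi$. Taking $\mathcal K=\mathcal X$ and using Proposition 3.4 proves (a), including the existence of a point with $\mathcal J=\chi$.

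Next take $\mathcal K$ to be the set of points at distance at least $\varepsilon$ from $\{\mathcal J=\chi\}$. Its weight must be exponentially smaller than $Z_n$. Hence
$$\operatorname{dist}\big((E_n,\mu_n,m_n),\{\mathcal J=\chi\}\big)\to0\quad\text{in probability},\tag{7.1}$$
which implies (c). ∎

**Theorem 2.** Let $(f,E)$ minimize (1.1) in the plane, and take polygons $U_k$ from Lemma 3.3. Then $\lambda(U_k)+\operatorname{Per}_\tau(U_k)\to\chi$. The component with the least eigenvalue has value at least $\chi$ on its own. So the other components have vanishing perimeter and area, and we discard them.

In the plane, taking the convex hull of a connected set does not increase its perimeter. A subsequence of these hulls converges to a convex set $U$ that contains $E$ up to a null set and has $\operatorname{Per}_\tau(U)\le\operatorname{Per}_\tau(E)$. So $(f,U)$ is also a minimizer, and $f$ is the principal eigenfunction of $U$. Since $f>0$ in $U$, we have $E=U$ a.e.

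We now use [BP2, Theorems 1.1 and 1.3, and the examples in §1.1]. For any norm used to measure boundary length, eigenvalue plus perimeter has a unique minimizer among planar Jordan domains, up to translation. It is convex and centrally symmetric, and it depends continuously on the norm in Hausdorff distance. It is a diamond for the $\ell^\infty$ norm and a square for the $\ell^1$ norm.

Applied to $\tau$ rotated by $90^\circ$, this gives the uniqueness of $U_\beta$. By scaling, $\beta^{1/3}U_\beta$ is the minimizer for $\tau_\beta/\beta$. By (1.2) this norm tends to $\|\cdot\|$, which proves the statement about $\beta\to\infty$.

It remains to prove Hausdorff convergence. By (7.1), it suffices to consider sequences of paths whose triples converge to $(U,f^2dx,m)$, where $U$ is a translate of $U_\beta$, $f$ is its eigenfunction, and $m$ is carried by $\partial U$. Since $f>0$ in $U$, every point of $\overline U$ is a limit of points of $R/N$.

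Conversely, suppose $R/N$ has a point at distance at least $2\varepsilon$ from $U$. By convexity and connectedness, a connected part of $R$ of diameter at least $\varepsilon N/2$ lies in a half-plane at distance $\varepsilon N$ from $NU$. This part meets at least $c\varepsilon N$ rows, or at least that many columns. Following each of them in a direction that stays in the half-plane, we reach a boundary site of $\widehat R$. So $m$ has mass at least $c\varepsilon$ away from $\partial U$, a contradiction. ∎
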